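\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\sm}{\setminus}
\newcommand{\fil}{\operatorname{fill}}

\begin{document}
\title{From partition functions to CLE($\kappa$) and SLE($\kappa,\rho$)'s}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the outermost contours of a planar lattice model converge to a simple Conformal Loop Ensemble as soon as its partition function has a conformal anomaly with central charge $c>0$ and its large contours keep away from the boundary, and that $c$ is then at most one. Among the consequences, the superposed contours of two independent critical Ising models converge to CLE$_4$, while those of three percolate.
\end{abstract}

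\section{Introduction}

There are two usual ways to say that a critical planar lattice model has central charge $c$. One concerns the finite-size corrections to its partition function. The other says that its interfaces converge to SLE$_\kappa$ curves or to a CLE$_\kappa$, where
\begin{equation}\label{ck}
c=\frac{(3\kappa-8)(6-\kappa)}{2\kappa}.
\end{equation}
We show that the first statement implies the second for any contour model whose large contours keep away from the boundary. Three notions are involved, and we begin with an informal account of them.

\begin{itemize}
\item A \emph{contour model} (or polymer gas) gives a non-negative weight to each finite connected set of lattice sites. A configuration in a set $V$ is a family of disjoint such sets in $V$, and its weight is the product of their weights. The sum of these products is the partition function $Z(V)$. The domain walls of Ising and Potts models, loop $O(n)$ models, random currents, random-cluster models and lattice loop-soups can all be written in this way.

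\item Remove from a domain $\La$ two sets $A$ and $B$, each attached to the boundary, that are far from each other. All bulk and boundary terms cancel in
\begin{equation}\label{I}
I(A,B)=\log\frac{Z(\La)\,Z(\La\sm(A\cup B))}{Z(\La\sm A)\,Z(\La\sm B)}.
\end{equation}
The model has \emph{central charge} $c$ if $I(A,B)$ is asymptotically $c$ times the mass of the Brownian loops that hit both $A$ and $B$. This is the conformal anomaly of $(\det\Delta)^{-c/2}$, in a form that makes sense for rough sets.

\item For $\kappa\in(8/3,4]$, a \emph{CLE$_\kappa$} is a conformally invariant random family of disjoint simple loops. Sheffield and Werner \cite{SW} realized it as the outer boundaries of the outermost clusters of a Brownian loop-soup of intensity $c\in(0,1]$. Werner and Wu \cite{WW} showed that gluing its loops to an independent restriction curve produces an SLE$_\kappa(\rho)$.
\end{itemize}

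Here is our main result. Its precise form is Theorem \ref{main}.

\begin{theorem}\label{first}
Consider a contour model with central charge $c>0$. If its large contours keep away from the boundary, then $c\le1$ and its outermost contours converge to CLE$_\kappa$, where $\kappa\in(8/3,4]$ solves (\ref{ck}). If $c>1$, then every rectangle is crossed by a contour with probability tending to one.
\end{theorem}

We assume no symmetry, no correlation inequality, no tightness of curves and no martingale observable. Under one more assumption, again on partition functions only, the boundary of an open contour converges to an SLE$_\kappa(\rho)$.

\medbreak

Partition functions multiply when independent models are superposed, so central charges add. The Ising model shows what this gives. The loop $O(1)$ model on the square lattice is the random even subgraph $\xi$ with weight $x^{|\xi|}$. It is the set of domain walls of the dual Ising model with $+$ boundary conditions, and it is critical at $x_c=\sqrt2-1$. Let $\omega_{N,t}$ be the union of $N$ independent critical copies and of an independent Bernoulli bond percolation of parameter $t\in[0,1)$. The trace of the critical double random current is $\omega_{2,x_c^2}$.

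\begin{theorem}\label{ising}
\begin{enumerate}
\item The connected components of $\omega_{N,t}$ form a contour model of central charge $N/2$.
\item Let $t\le x_c^2$. Then $\omega_{1,t}$ converges to CLE$_3$ and $\omega_{2,t}$ converges to CLE$_4$. If one of the two copies in $\omega_{2,t}$ has sources at two boundary points, the right boundary of the component of the sources converges to SLE$_4(2\sqrt2-2)$. If both copies have these sources, it converges to SLE$_4(2)$.
\item Let $N\ge3$. There is $x_N<x_c$ such that, for all $x\in(x_N,x_c]$, the union of $N$ independent loop $O(1)$ configurations on $\mathbb Z^2$ almost surely has an infinite component.
\end{enumerate}
\end{theorem}

For $N\le2$ and $x\le x_c$ there is no infinite component, since the double current has none \cite{ADS}. The difference does not come from edge density, which is about $0.378$ for three critical loop configurations and about $0.396$ for the critical double current.

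\medbreak

Some comments place these results among earlier ones.
\begin{enumerate}
\item The existing convergence proofs use the structure of a particular model. Examples are \cite{BH} for the Ising model, \cite{Lu} for random walk loop-soups, \cite{DLQ1,DLQ2} for double currents, and the recent preprints \cite{ADHLM,OA} for random-cluster models. The characterization of CLE in \cite{SW} is general, but it assumes a conformally invariant family of simple loops. Here both properties are conclusions.

\item Our starting point is the change-of-domain formula in \cite[Section 3]{WW}, which has an exact counterpart (\ref{RN}) in every contour model. Benoist \cite{Be} asked whether such a formula characterizes the Ising loop measure. For conformally invariant measures on one loop or one hull in the continuum, uniqueness was proved by Baverez and Jego \cite{BJ} and by Cai and Gao \cite{CG}. The idea of iterating the formula along the generations of an auxiliary loop-soup is taken from \cite{CG}. What we add is a way to run and to stop this iteration on the lattice, without conformal invariance and for all $c>0$, and a way to recover the whole ensemble from it.

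\item Some cases of the second part of Theorem \ref{ising} are known in stronger topologies: $\omega_{1,0}$ \cite{BH}, the single current \cite{CX} and the double current \cite{DLQ1}. We use the first as an input, together with one a priori estimate from \cite{DLQ2}. It is observed in \cite{WW} that an SLE$_3$ can be placed to the left of an SLE$_4(2\sqrt2-2)$. Theorem \ref{ising} realizes such a coupling on the lattice, by superposing a Dobrushin configuration and an independent $+$ configuration.

\item The boundary assumption cannot be dropped. The FK-Ising model has the same ratios (\ref{I}) as the loop $O(1)$ model, but its limit is CLE$_{16/3}$.
\end{enumerate}

\section{Preliminaries}

This section fixes the notation, collects the facts on loop-soups that we need, and ends with the precise theorem.

\subsection{Hulls}

Let $D$ be an open rectangle with integer corners. We write $d$ for the Euclidean distance between sets and $U_r(X)$ for the closed $r$-neighborhood of $X$ in $\overline D$. Convergence of compact sets is in the Hausdorff metric. The filling $\fil(X)$ of a compact set $X$ is the complement of the unbounded component of $\mathbb C\sm X$. We use two facts from plane topology:
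\begin{itemize}
\item[(T1)] If compact sets $X_k$ decrease to $X$, then $\fil(X_k)$ decreases to $\fil(X)$.
\item[(T2)] If $X\cap Y$ is connected, then $\fil(X\cup Y)=\fil(X)\cup\fil(Y)$ (Janiszewski's theorem).
\end{itemize}

A \emph{hull} is a compact set $X\subset\overline D$ such that $X\cup\partial D$ is connected. Limits and finite unions of hulls are hulls. A hull that avoids a compact set $K\subset\overline D$ also avoids $\fil(K)$. A \emph{tube} is a set $U_r(\pi)$, where $r>0$ is rational and $\pi$ is a polygonal path in $\overline D$ with rational vertices that starts on $\partial D$. The complement of $\fil(K)$ in $\overline D$ is the union of the tubes that avoid $K$. So, for random $K$, the law of $\fil(K)$ is determined by the probabilities that $K$ avoids finite unions of tubes.

Tile $\overline D$ by closed squares of side $1/n$, called cells, and let $\La=\La_n$ be the set of cells. Two cells are adjacent if they share a side, so that $\La$ is a piece of the square lattice. For sets of cells, intersections and differences are taken cell by cell, while distances and limits refer to their unions in the plane. A \emph{lattice hull} is a set of cells each of whose components touches $\partial D$. If $X$ is a hull, the set $[X]_n$ of cells that meet it is a lattice hull, and $[X]_n\to X$. A \emph{polygonal hull} is the union of the cells of a lattice hull for some fixed mesh.

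\subsection{Loop-soups and CLEs}

Let $\mu$ be one half of the Brownian loop measure of \cite{LW} in $D$, and let $m(A,B)$ be the $\mu$-mass of the loops that hit both $A$ and $B$. The loops with diameter at least $\eps$ have finite mass. The loop-soup is the Poisson process with intensity $c\mu$ (see \cite{Lu} for this normalization). Its loops that avoid a hull $S$ form the soup in $D\sm S$, and the components of $D\sm S$ are simply connected. Put
$$p_S(A,B)=P(\text{no finite chain of intersecting loops in $D\sm S$ joins $A$ to $B$}).$$

We use the following results of \cite{SW}, which are transported to other domains by conformal maps. If $c>1$, the soup has a single cluster. If $0<c\le1$, then in the unit disc no cluster has a closure that touches the boundary, and only finitely many have diameter above a given $\eps$. The filled closures of the outermost clusters are disjoint closed Jordan domains, bounded by the loops of a CLE$_\kappa$. We call them \emph{discs}. Given the discs that meet a hull, the other discs form independent CLEs in the remaining components.

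\begin{lemma}\label{soup}
(a) If hulls $X_n$ converge to $X$, then $\mu$-almost every loop that hits $X$ hits $X_n$ for all large $n$. In particular $m$ is continuous at pairs of disjoint hulls.

(b) Let $c\le1$ and let $A,B$ be disjoint hulls. Let $A^*$ be the closure of the union of $A$ and of the clusters of the soup in $D\sm B$ that hit $A$. Then $A^*\cap B=\emptyset$ almost surely, and $p_\emptyset(A,B)>0$.

(c) For $c\le1$ and hulls $S,A,B$, the probability that no disc of the CLE in $D\sm S$ meets both $A$ and $B$ is $p_S(A,B)$.
\end{lemma}

\begin{proof}
(a) Just after hitting $X$, a Brownian path separates a neighborhood of the hitting point from $\partial D$. For large $n$, the hull $X_n$ joins this neighborhood to $\partial D$.

(b) Let $\ell=d(A,B)$. Only finitely many components of $D\sm B$ meet $A$. Map one of them conformally onto the unit disc. A cluster that hits $A$ and leaves $U_{\ell/2}(A)$ has an image whose diameter is bounded below, because in $U_{\ell/2}(A)$ the boundary of the component is a part of $\partial D$. So there are finitely many such clusters, and the closure of each avoids $B$. It follows that $p_\emptyset(A,B)\ge E\exp(-c\,m(A^*,B))>0$.

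(c) A cluster of the soup in $D\sm S$ that avoids a hull $X$ is a cluster of the soup in $D\sm(S\cup X)$. Its closure is then compact in a simply connected component of that set, and so is its filling. Hence a disc meets $X$ only if its outermost cluster hits $X$. Conversely, every cluster lies in a disc.
\end{proof}

Now fix $a,b\in\partial D$ and let $J$ be the closed arc of $\partial D$ that lies to the left when one goes from $a$ to $b$. The one-sided restriction curve $\gamma$ of exponent $\alpha>0$ \cite{LSW} avoids a hull $A$ disjoint from $J$ with probability $(\mathcal H_{D\sm A}(a,b)/\mathcal H_D(a,b))^\alpha$, where $\mathcal H$ is the boundary Poisson kernel. The theorem of \cite{WW} states that the right boundary of the union of $\gamma$ with the discs of an independent CLE$_\kappa$ that it meets is an SLE$_\kappa(\rho)$, where $\rho>-2$ solves
\begin{equation}\label{rho}
\alpha=\frac{(\rho+2)(\rho+6-\kappa)}{4\kappa}.
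\end{equation}

\subsection{Contour models}

A contour is a non-empty connected set of cells. For each $n$, every contour $P$ has a weight $w_n(P)\ge0$, and these weights are arbitrary. For $V\subset\La$, let $Z(V)$ be the sum of $\prod w_n(P)$ over the families of disjoint contours in $V$, including the empty family. Let $\mathbf P_V$ be the associated probability measure.

Let $S\subset B$ be lattice hulls. Under $\mathbf P_{\La\sm S}$, the \emph{set explored from $B$} is the union $K$ of $B$ and of the contours that intersect $B$. It is a lattice hull. Given these contours, the other ones have law $\mathbf P_{\La\sm K}$. Moreover
$$\mathbf P_{\La\sm S}(K=k)=W(k)\,Z(\La\sm k)/Z(\La\sm S),$$
where $W(k)$ is the total weight of the families of disjoint contours in $\La\sm S$ that all intersect $B$ and whose union with $B$ is $k$. Removing a set $h$ disjoint from $k$ does not change $W(k)$. Therefore
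\begin{equation}\label{RN}
\mathbf P_{\La\sm S}(K=k)=e^{-I(h,k)+I(h,S)}\;\mathbf P_{\La\sm(S\cup h)}(K=k).
\end{equation}

An \emph{open contour} is described by a second family of weights $w'_n(P)\ge0$. Put
$$Y(H)=\sum_{P\cap H=\emptyset}w'_n(P)\,\frac{Z(\La\sm(H\cup P))}{Z(\La\sm H)}.$$
The open contour $P_0$ is chosen with probability proportional to $w_n'(P_0)Z(\La\sm P_0)$. The interface created by Dobrushin boundary conditions is the basic example.

\subsection{Main statement}

The hypotheses are the following.
\begin{itemize}
\item[(H1)] (Central charge $c$.) For each $\eps>0$, we have $I(A,B)-c\,m(A,B)\to0$ as $n\to\infty$, uniformly over lattice hulls with $d(A,B)\ge\eps$.

\item[(H2)] (Large contours keep away from the boundary.) For a lattice hull $H$, consider the $\mathbf P_{\La\sm H}$-probability that some contour has both a point within distance $\delta$ of $H$ and a point at distance at least $\eps$ from $H$. Let $\varphi(\eps,\delta)$ be the $\limsup$ in $n$ of its supremum over $H$. Then $\varphi(\eps,\delta)\to0$ as $\delta\to0$, for each $\eps>0$.

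\item[(H3)] (Boundary exponent $\alpha$.) We have $Y(\emptyset)>0$ and $Y(H)\le Y(\emptyset)$ for all lattice hulls $H$. If lattice hulls $H_n$ converge to a hull $H$ disjoint from $J$, then $Y(H_n)/Y(\emptyset)\to P(\gamma\cap H=\emptyset)$.
\end{itemize}

Let $\Pi_n$ be the family made of the contours of a sample of $\mathbf P_\La$ and of all one-point subsets of $\overline D$. It is a closed subset of the compact space of compact subsets of $\overline D$. So $\Pi_n$ always has subsequential limits in law, and their elements are compact connected sets.

\begin{theorem}\label{main}
Assume (H1) with $c>0$.
\begin{itemize}
\item[(i)] If $c>1$, then for any two vertical segments that cross $D$, the probability that some contour meets both tends to $1$. Moreover (H2) fails.
\item[(ii)] If (H2) holds, then $c\le1$. Every subsequential limit $\Pi$ of $\Pi_n$ can be coupled with a CLE$_\kappa$ in such a way that each disc is the filling of an element of $\Pi$, and each element of $\Pi$ is a point or lies in a disc.
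\item[(iii)] If (H2) and (H3) hold, then for every hull $A$ disjoint from $J$, the probability that $P_0\cap[A]_n=\emptyset$ converges to the probability that an SLE$_\kappa(\rho)$ from $a$ to $b$ avoids $A$, with $\rho$ as in (\ref{rho}).
\end{itemize}
\end{theorem}

Convergence to CLE$_\kappa$ and to SLE$_\kappa(\rho)$ is always meant in the sense of (ii) and (iii).

\section{Identification of the explored sets}

The theorem rests on two lemmas. The first identifies the limit of one exploration, and the second passes from explorations to individual contours.

\begin{lemma}\label{one}
Assume (H1) with $c>0$. Let $S_n\subset B_n$ be lattice hulls that converge to $S\subset B$, and let $K_n$ be the set explored from $B_n$ under $\mathbf P_{\La\sm S_n}$. Let $A$ be a hull disjoint from $B$. Then, for every $\delta>0$,
\begin{equation}\label{upper}
\limsup_{n\to\infty}\mathbf P_{\La\sm S_n}(d(K_n,A)\ge\delta)\le p_S(A,B).
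\end{equation}
If also $c\le1$ and (H2) holds, then
\begin{equation}\label{lower}
\lim_{\delta\to0}\liminf_{n\to\infty}\mathbf P_{\La\sm S_n}(d(K_n,A)\ge\delta)\ge p_S(A,B).
\end{equation}
\end{lemma}

In the second case, any subsequential limit $K$ of $K_n$ avoids $A$ with probability $p_S(A,B)$. By Lemma \ref{soup}(c), $\fil(K)$ is then distributed as the filling of the union of $B$ with the discs of a CLE$_\kappa$ in $D\sm S$ that meet $B$.

\begin{lemma}\label{two}
If (H1) and (H2) hold with $0<c\le1$, then the coupling in Theorem \ref{main}(ii) exists.
\end{lemma}

Lemma \ref{two} is proved in the next section. Here we prove Lemma \ref{one} and the rest of the theorem.

\begin{proof}[Proof of Lemma \ref{one}]
\emph{Step 1: generations of an auxiliary soup.} Take a loop-soup of intensity $c$ in $D$. For a lattice hull $k$, put $A_k^0=[A]_n$. Obtain $A_k^{j+1}$ from $A_k^j$ by adding all the cells hit by the loops that hit $A_k^j$ and avoid $k$. These sets are lattice hulls. We write $A^j$ for $A^j_{S_n}$.

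Fix $j$ and suppose that $k_n\to k$. Then, almost surely,
\begin{equation}\label{obs}
\begin{array}{c}\text{every limit point of the sets $A^j_{k_n}$ lies in $A$,}\\ \text{or in a cluster of the soup in $D\sm k$ that hits $A$.}\end{array}
\end{equation}
Indeed, a point of $A_{k_n}^j$ is joined to $A$ by at most $j$ loops that avoid $k_n$, with gaps of size at most $\sqrt2/n$. Only finitely many loops exceed a given diameter. So, along a subsequence, each of these loops is constant or shrinks to a point. In the limit the gaps close, and the constant loops form a chain from $A$ to the limit point. They avoid $k$ by Lemma \ref{soup}(a).

\emph{Step 2: an exchange identity.} Fix $\eta>0$ and $j\ge1$. Let $k\supset B_n$ and $h^0\subset\dots\subset h^j$ be lattice hulls with $h^0=[A]_n$ and $d(h^j,k)\ge\eta$. The event that $A^i=h^i$ for all $i\le j$ depends only on the loops in $D\sm S_n$ that hit $h^{j-1}$. On this event they all lie in $h^j$, so none of them hits $k$. The loops that hit $k$ are independent of those that do not, and hence
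$$P(A^i=h^i,\ i\le j)=e^{-c\,m(h^{j-1},k)+c\,m(h^{j-1},S_n)}\;P(A_k^i=h^i,\ i\le j).$$
Compare this with (\ref{RN}) for $h=h^{j-1}$. By (H1) the two exponential factors agree up to a factor $1+o(1)$, which is uniform once $\eta$ is fixed. Thus
\begin{multline*}
\mathbf P_{\La\sm S_n}(K=k)\,P(A_k^i=h^i,\ i\le j)\\
=(1+o(1))\,P(A^i=h^i,\ i\le j)\,\mathbf P_{\La\sm(S_n\cup h^{j-1})}(K=k).
\end{multline*}
We sum over all $k$ and $(h^i)$ with $d(h^j,k)\ge\eta$. This gives, uniformly in $j$,
\begin{multline}\label{star}
\sum_k\mathbf P_{\La\sm S_n}(K=k)\,P\big(d(A_k^j,k)\ge\eta\big)\\
=E\Big[1_{d(A^j,B_n)\ge\eta}\;\mathbf P_{\La\sm(S_n\cup A^{j-1})}\big(d(K,A^j)\ge\eta\big)\Big]+o(1).
\end{multline}
On the left, the contours are sampled first and the soup lives in their complement. On the right, the order is reversed.

\emph{Step 3: the upper bound.} Fix $j$ and $\delta$. We claim that
$$\lim_{\eta\to0}\ \liminf_{n\to\infty}\ \inf_{k:\,d(k,A)\ge\delta}P\big(d(A_k^j,k)\ge\eta\big)=1.$$
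Otherwise there are, along a subsequence, $\eta_n\to0$ and $k_n\to k$ with $d(k,A)\ge\delta$, for which $P(d(A^j_{k_n},k_n)<\eta_n)$ stays bounded below. But by (\ref{obs}), almost surely no limit point of $A^j_{k_n}$ lies in $k$. This is a contradiction.

So the left side of (\ref{star}) is at least $\mathbf P_{\La\sm S_n}(d(K_n,A)\ge\delta)$, up to an error that vanishes as $n\to\infty$ and then $\eta\to0$. The right side is at most $P(d(A^j,B_n)>0)+o(1)$. Suppose that a chain of at most $j$ loops in $D\sm S$ joins $A$ to $B$. For large $n$ it avoids $S_n$, so it lies in $A^j$, and it hits $B_n$ by Lemma \ref{soup}(a). The $\limsup$ in (\ref{upper}) is therefore at most the probability that there is no such chain. Letting $j\to\infty$ gives (\ref{upper}).

\emph{Step 4: the lower bound.} Fix $\eps>2\eta>0$ and an integer $M$. At most $C\eta^{-2}$ indices $j$ satisfy $A^j\not\subset U_\eta(A^{j-1})$, since these indices provide $\eta$-separated points of $\overline D$. So we can choose $j=j(n)\le M$ for which this event has probability at most $C/(\eta^2M)$.

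Suppose that $A^j\subset U_\eta(A^{j-1})$ and $d(A^M,B_n)\ge2\eps$, and put $H=S_n\cup A^{j-1}$. If $d(K,A^j)<\eta$, then some contour runs from $B_n$ to within distance $2\eta$ of $A^{j-1}$. It has a point at distance exactly $\eps$ from $A^{j-1}$. This point is at distance at least $\eps$ from $B_n\supset S_n$, and hence from $H$. By (H2), the probability inside the expectation in (\ref{star}) is at least $1-\varphi(\eps,2\eta)-o(1)$.

When no chain in $D\sm S$ joins $A$ to $B$, (\ref{obs}) places all limit points of $A^M$ in the set $A^*$ of Lemma \ref{soup}(b). Also, the left side of (\ref{star}) is at most $\mathbf P_{\La\sm S_n}(d(K_n,A)\ge\eta)$. The $\liminf$ of this last probability is therefore at least
$$p_S(A,B)-P\big(d(A^*,B)\le2\eps\big)-\frac{C}{\eta^2M}-\varphi(\eps,2\eta).$$
Let $M\to\infty$, then $\eta\to0$, then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, given Lemma \ref{two}]
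Let $c>1$, and let the two segments have abscissas $u<v$. Take for $B$ and $A$ vertical segments across $D$ slightly to the left of $u$ and slightly to the right of $v$. The soup has a single cluster, so $p_\emptyset(A,B)=0$, and (\ref{upper}) gives the first claim of (i).

Keep $A$, and now let $S$ and $B$ be the parts of $\overline D$ to the left of $u$ and of $u+\delta/2$. Again $p_S(A,B)=0$. So $\varphi(v-u,\delta)=1$ for all small $\delta$, and (H2) fails. This proves (i), and with Lemma \ref{two} it proves (ii).

For (iii), let $K_n$ be the set explored from $[A]_n$ under $\mathbf P_\La$. Summing over the contours that intersect $[A]_n$ gives the exact formula
$$P(P_0\cap[A]_n=\emptyset)=\mathbf E_\La\big[Y(K_n)\big]/Y(\emptyset).$$
By Lemma \ref{one}, any limit of $K_n$ has the same filling, in law, as the union $\tilde A$ of $A$ with the discs that meet it. This set avoids $J$. By (H3) and bounded convergence, the right side tends to $P(\gamma\cap\tilde A=\emptyset)$, with $\gamma$ independent of the CLE. Now $\gamma$ avoids $\tilde A$ exactly when $A$ avoids $\gamma$ and all the discs that $\gamma$ meets. By \cite{WW}, this has the same probability as the event that an SLE$_\kappa(\rho)$ avoids $A$.
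\end{proof}

\section{Proof of Lemma \ref{two}}

Lemma \ref{one} describes only the filling of an explored set. It says nothing about the regions that the exploration encloses, and it does not say whether a loop on the boundary of the filling comes from one contour or from many. We therefore use an exploration that encloses no large disc, and we use (H2) to show that each of its steps is due to a single contour.

\subsection{Exploring along segments}

A \emph{piece} is a closed horizontal segment in $\overline D$ with rational endpoints. For each finite sequence $s$ of pieces we define a lattice hull $K_n(s)$ from a sample of $\mathbf P_\La$. For the empty sequence, it is the set explored from the leftmost column of cells. Given $K_n(s)$ and a piece $p$, let $B_n(s,p)$ be the union of $K_n(s)$, of the cells that meet $p$, and of a shortest path of cells between them. Let $K_n(s,p)$ be the set explored from $B_n(s,p)$.

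There are countably many sequences. So we may assume that $\Pi_n$ and all these sets converge jointly in law, and we drop the index $n$ for the limits. Put $F(s)=\fil(K(s))$. By Lemma \ref{one}, $F(\emptyset)$ is the left side of $D$. By the \emph{past} of $s$ we mean the sets $K(s')$ for the initial parts $s'$ of $s$, including $s$ itself.

Suppose that $p$ meets $\partial F(s)$ or the last piece of $s$. Then $p$ meets $K(s)$, and so $B(s,p)=K(s)\cup p$. Lemma \ref{one} holds for every convergent sequence $S_n\subset B_n$. By Skorokhod's representation and Fatou's lemma, it therefore applies conditionally on the past. It shows that $F(s,p)$ is conditionally distributed as
\begin{equation}\label{kernel}
\fil\big(F(s)\cup p\cup\{\text{the discs that meet $p$ in a CLE$_\kappa$ in $D\sm F(s)$}\}\big).
\end{equation}

The same transition rule describes the successive filled sets when one explores a CLE$_\kappa$ $\Gamma$ in $D$ along pieces. Hence, for any rule that selects such a piece $p$ from the filled sets seen so far, \emph{we can couple $(\Pi,K(\cdot))$ and $\Gamma$ so that the two sequences of filled sets coincide.}

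\subsection{One contour per step}

Fix $\tau>2\delta>0$, and let $p$ have length at most $\delta$ and meet $K(s)$. Call the step $(s,p)$ \emph{long} if $K(s,p)$ has a point at distance at least $\tau$ from $K(s)$. Call it \emph{bad} if there is no $P\in\Pi$ such that
\begin{equation}\label{single}
K(s,p)\subset U_{2\tau}(K(s)\cup P).
\end{equation}
We claim that
\begin{equation}\label{bad}
P(\text{bad}\mid\text{past})\le\varphi(\tau,2\delta)\,P(\text{long}\mid\text{past}).
\end{equation}

On the lattice, reveal the cells of $B_n(s,p)\sm K_n(s)$ one at a time, each with the contour that contains it, in an order that keeps the revealed set a lattice hull. For large $n$ these cells lie within distance $2\delta$ of $K_n(s)$. Stop at the first contour $P$ that has a point at distance at least $\tau$ from $K_n(s)$. If there is none, the step is not bad. Otherwise the step is long, and the revealed hull $H$ lies in $U_\tau(K_n(s))\cup P$. The contours still to be revealed come within distance $2\delta$ of $H$. By (H2), they all lie in $U_\tau(H)$ with conditional probability at least $1-\varphi(\tau,2\delta)-o(1)$, and then (\ref{single}) holds. Being bad is an open condition and being long is a closed one, so (\ref{bad}) follows in the limit.

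An exploration has at most $C\tau^{-2}$ long steps. So, however many steps of length at most $\delta$ we take, the conditional probability that one of them is bad is at most
\begin{equation}\label{badrun}
C\tau^{-2}\varphi(\tau,2\delta).
\end{equation}

\subsection{Finding the discs}

Fix rational points $z_1,\dots,z_r$ in $D$ and $0<\theta<\eps$. Call a disc \emph{fat} if it contains a ball of radius $2\eps$. We explore in successive \emph{runs}, until the filled set contains all the $z_i$.

Let $F$ be the filled set at the start of the $k$-th run, and let $z$ be the first of the points $z_i$ outside $F$. Let $\sigma$ be the horizontal segment from the left side of $D$ to $z$, and let $x$ be the rightmost point of $F\cap\sigma$. Cut $\sigma$ into equal pieces of length at most $\delta$. Add these pieces from left to right, starting with the rightmost piece $p_1$ that contains $x$. Let $F'$ be the filled set after this first step. The run stops when the filled set is no longer contained in $F'\cup U_\eps(\sigma)$, or when $z$ is reached. The parameters $\tau$ and $\delta$ will be chosen as functions of $F$ and $k$.

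Let us see what a run does to $\Gamma$ when $z$ lies in a fat disc. Every disc is contained in $F$ or disjoint from it. Among the discs that meet $(x,z]$, finitely many are not contained in $U_\eps(\sigma)$, and they include all the fat ones. Let $L$ be the first of them, and let $y$ be the point where the segment first meets it. Let $X$ be the union of $[x,y]$ and of the discs that meet $(x,y)$, and put $G=F\cup\fil(X)$.

The set $U_\eps(\sigma)$ is convex, so it contains $\fil(X)$. A connected set that avoids $X$ and leaves $U_\eps(\sigma)$ therefore avoids $\fil(X)$. This applies to $L\sm\{y\}$, and to every other fat disc outside $F$. So $G\cap L=\{y\}$, and those other fat discs avoid $G\cup L$. Since $F\cap X=\{x\}$, (T2) shows that $G$ and $G\cup L$ are equal to their fillings.

Now let $\delta\to0$ with $\Gamma$ fixed. The discs outside $F$ that meet $p_1$ become uniformly small. So do the discs other than $L$ that come within distance $\delta$ of $y$. Let $X'$ be the union of the pieces added so far and of the discs outside $F$ that meet them. Then $X'\cap(F\cup p_1)=p_1$, so by (T2) the current filled set is $\fil(F\cup p_1)\cup\fil(X')$. Also $F'\to F$ by (T1). It follows that, for small $\delta$, the run stops exactly at the first piece that meets $L$.

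Let $F^-$ and $F^+$ be the filled sets before and after this last step. By (T1),
\begin{equation}\label{sand}
F^-\subset U_{o(1)}(G),\qquad G\cup L\subset F^+\subset U_{o(1)}(G\cup L).
\end{equation}
In particular, for small $\delta$, the run absorbs no fat disc other than $L$. Also $\partial L\subset\partial(G\cup L)$, so every point of $\partial L$ is within distance $o(1)$ of $\partial F^+$.

We can now choose the parameters. First take $\tau<\theta/10$ so small that the event
$$\partial L\cap U_{5\tau}(G)\not\subset U_{\theta/2}(y)$$
has conditional probability at most $\theta2^{-k}$. Then take $\delta$ so small that (\ref{badrun}) is at most $\theta2^{-k}$, and that the above description, with all the $o(1)$ terms below $\tau$, fails with conditional probability at most $\theta2^{-k}$.

Couple $(\Pi,K(\cdot))$ and $\Gamma$ for this rule. Suppose that all the $z_i$ lie in fat discs, and that none of the exceptional events occurs. The latter have total probability at most $3\theta$. Each run absorbs a new disc of diameter larger than $\eps$, so the exploration ends. The disc of each $z_i$ is then the disc $L$ of some run.

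Let $(s,p)$ be the last step of that run, and take $P$ as in (\ref{single}). A point of $\partial L\sm U_{\theta/2}(y)$ is within distance $\tau$ of a point of $\partial F^+\subset K(s,p)$. By (\ref{sand}), the latter point is at distance more than $3\tau$ from $F^-\supset K(s)$. So it is within distance $2\tau$ of $P$. As $\partial L$ is connected and has diameter larger than $\theta$, we get $\partial L\subset U_{2\theta}(P)$.

Finally let $\theta\to0$, then $\eps\to0$, and then $r\to\infty$ along an enumeration of the rational points. The couplings are tight, since their marginals are fixed, and each $z_i$ almost surely lies in a disc. In a limiting coupling, \emph{the boundary of every disc of $\Gamma$ is contained in an element of $\Pi$.}

\subsection{There are no other contours}

In this coupling, let $A$ and $B$ be disjoint tubes. If a disc meets the interiors of both, then so does its boundary, and hence so does an element of $\Pi$. The first event has probability $1-p_\emptyset(A,B)$, by Lemma \ref{soup}(a) and (c). By (\ref{lower}), the last event has probability at most $1-p_\emptyset(A,B)$. So the two events almost surely coincide, for all pairs of tubes at once.

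Suppose that an element of $\Pi$ is neither a point nor contained in a disc. Then it has two distinct points $u,v$ that do not lie in a common disc. By Moore's theorem \cite{Mo}, collapsing each disc to a point turns $\overline D$ into a closed topological disc. Join the images of $u$ and $v$ to its boundary by disjoint arcs, and pull back disjoint connected open neighborhoods of these arcs. We get two disjoint connected open subsets of $\overline D$ that reach $\partial D$, and no disc meets both. They contain tubes with $u$ and $v$ in their respective interiors. This contradicts the previous paragraph.

So every element of $\Pi$ is a point or lies in a disc. An element that contains $\partial L$ must then lie in $L$, and its filling is $L$. This proves Lemma \ref{two}, and with it Theorem \ref{main}. \qed

\section{Consequences for the Ising model}

To apply the theorem we need the central charge of one Ising model in rough domains. We get it from a general converse. We call $Z$ \emph{log-supermodular} if $Z(V\cup V')Z(V\cap V')\ge Z(V)Z(V')$ for all $V,V'\subset\La$.

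\begin{proposition}\label{converse}
Suppose that $Z$ is log-supermodular, that (H2) holds, and that $0<c\le1$. Suppose that for all polygonal hulls $S\subset T$ and $B$ with $B\cap T=\emptyset$,
\begin{equation}\label{poly}
\mathbf P_{\La\sm[S]_n}(\text{no contour intersects both $[B]_n$ and $[T]_n$})\to p_S(B,T).
\end{equation}
Then (H1) holds.
\end{proposition}

Lemmas \ref{one} and \ref{soup}(a) give the opposite implication. So, for log-supermodular models that satisfy (H2), the two meanings of the central charge are equivalent.

\begin{proof}
Let $A\subset A'$ be lattice hulls. By log-supermodularity, $I(A',k)-I(A,k)$ is non-negative and increasing in $k$, for $k$ disjoint from $A'$. Let $K$ be the set explored from a lattice hull $B$ disjoint from $A'$. As in (\ref{RN}), for $k\cap A'=\emptyset$,
$$\mathbf P_{\La\sm A}(K=k)=e^{-I(A',k)+I(A,k)}\,\mathbf P_{\La\sm A'}(K=k).$$
Since $k\supset B$, summing gives $\mathbf P_{\La\sm A}(K\cap A'=\emptyset)\le e^{-I(A',B)+I(A,B)}$. Suppose that $d(A,B)\ge\eps>2\delta$ and $A'\subset\fil(U_\delta(A))$. A contour from $B$ to $A'$ then comes within distance $\delta$ of $A$. So, uniformly,
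\begin{equation}\label{cont}
0\le I(A',B)-I(A,B)\le-\log(1-\varphi(\eps,\delta))+o(1).
\end{equation}

By compactness, it suffices to prove (H1) along sequences that converge to two disjoint hulls. By (\ref{cont}) in each variable and the continuity of $m$, we may replace these hulls by slightly larger polygonal ones. We thus have to show that $I([A]_n,[B]_n)\to c\,m(A,B)$ for disjoint polygonal hulls $A$ and $B$.

Let $B'\subset U_\delta(B)$ be a polygonal hull that is a neighborhood of $B$. Let $T$ be the closure of $\overline D\sm\fil(B')$. It is a polygonal hull that contains $A$ and avoids $B$. On the event in (\ref{poly}), the set explored from $[B]_n$ lies between $[B]_n$ and $[\fil(B')]_n$. By (\ref{RN}), the logarithm of the ratio of the probabilities in (\ref{poly}) for $S=A$ and for $S=\emptyset$ lies between
$$I([A]_n,[B]_n)\quad\text{and}\quad I([A]_n,[\fil(B')]_n).$$
This logarithm converges to $\log(p_A(B,T)/p_\emptyset(B,T))$, which is finite by Lemma \ref{soup}(b).

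Condition on the soup in $D\sm A$, on the event that it does not join $B$ to $T$. The union of $B$ and of the clusters that hit it then lies between $B$ and $\fil(B')$. The full soup does not join $B$ to $T$ exactly when no loop hits both this union and $A$. So the limit lies between $c\,m(A,B)$ and $c\,m(A,B')$. Let $\delta\to0$, and use (\ref{cont}) and the continuity of $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ising}]
We view $\La$ as a graph and write $E(V)$ for the set of edges with both ends in $V$. The contours of $\omega_{N,t}$ are the vertex sets of its components that contain an edge. Giving each Bernoulli edge the weight $t/(1-t)$, we get a contour model with partition function
$$Z_1(V)^N(1-t)^{-|E(V)|},\qquad Z_1(V)=\sum_{\xi\subset E(V)\text{ even}}x_c^{|\xi|}.$$
The factor $(1-t)^{-|E(V)|}$ cancels in (\ref{I}) when no edge joins $A$ to $B$. So the first part reduces to (H1) for $Z_1$ with $c=1/2$.

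\medbreak
\emph{Hypothesis (H2).} This property passes to subgraphs. To obtain it for $N\le2$ and $t\le x_c^2$, it is thus enough to treat the double current. We use the upper bound in \cite[Theorem 1.2]{DLQ2}. Let $\Omega$ be a lattice domain bounded by a self-avoiding polygon, which contains $[-2R,2R]^2$ but not $[-3R,3R]^2$. Then the critical sourceless double current in $\Omega$ joins $[-R,R]^2$ to a vertex within distance $r$ of $\partial\Omega$ with probability at most $f(r/R)$, where $f$ is universal and $f(0+)=0$. We may take $f$ non-decreasing.

Let $\delta\ll\tau\ll\eps$, and consider a contour as in (H2). Suppose first that it has a point at distance at least $\tau$ from $H\cup\partial D$. Choose a nearby vertex $u$ in a fixed $(\tau/100)$-net, and let $\Omega$ be the two-connected block of $\La\sm H$ that contains $u$. As $H$ is a lattice hull, $\Omega$ is bounded by a self-avoiding polygon and has no holes. Sourceless currents factorize over blocks. The estimate, centred at $u$ and with some $R\ge\tau n/4$, shows that this case has probability at most $C\tau^{-2}f(C\delta/\tau)$ for large $n$.

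Otherwise the contour contains a path of diameter at least $\eps/3$ that stays within distance $\tau$ of $\partial D$ and at distance at least $\eps/2$ from $H$. Place $O(1/\eps)$ squares of side $4\tau$ with centres on $\partial D$, at spacing at most $\eps/100$ and including the corners. The path joins one of them to the boundary of the concentric square of side $\eps/10$. Call $X$ and $X'$ the corresponding connected sets of vertices of $V=\La\sm H$.

As in \cite{DLQ2}, raising the coupling constant of an edge $e$ inside $X'$ makes the connection more likely. Indeed, for $k\cap X'=\emptyset$, the probability that the set explored from $X$ equals $k$ has logarithmic derivative $2(\langle\sigma_e\rangle_{V\sm k}-\langle\sigma_e\rangle_V)$. Here $\sigma_e$ is the product of the two spins of $e$ in the Ising model with free boundary conditions. This derivative is non-positive by Griffiths' inequality. The same holds with $X$ and $X'$ exchanged.

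We may therefore contract $X$ and $X'$ to two vertices. By the switching lemma, the connection probability becomes the square of their spin correlation. This correlation is at most the probability that the critical FK-Ising model with wired boundary conditions crosses the annulus between the two squares. It tends to $0$ with $\tau/\eps$, uniformly in large $n$, by the crossing estimates of \cite{DHN}. Letting $\delta\to0$ and then $\tau\to0$ proves (H2).

\medbreak
\emph{Hypothesis (H1).} Adding an edge $e$ to a graph multiplies its sum over even subgraphs by $1+x_c\langle\sigma_e\rangle$. By Griffiths' inequalities, this factor is at least $1$ and increases with the graph. Since $E(V\cap V')=E(V)\cap E(V')$ and $E(V\cup V')\supset E(V)\cup E(V')$, it follows that $Z_1$ is log-supermodular.

The theorem of \cite{BH} states that the domain-wall loops of the critical Ising model with $+$ boundary conditions in a Jordan domain converge to a nested CLE$_3$, with the macroscopic loops matched uniformly. For a polygonal hull $S$, the components of $D\sm S$ are Jordan domains. A contour intersects a lattice hull if and only if its outer boundary does, and this boundary is a domain-wall loop. Conversely, each such loop lies in a contour.

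If no disc of the limit meets both $B$ and $T$, then for large $n$ no contour intersects both $[B]_n$ and $[T]_n$. If a disc meets both, then by Lemma \ref{soup}(a) and (c) its boundary almost surely meets both interiors, and so does a contour for large $n$. This is (\ref{poly}) with $c=1/2$. Proposition \ref{converse} now gives the first part of the theorem, and Theorem \ref{main}(ii) gives the two CLE limits.

\medbreak
\emph{Sources.} Let $a,b\in\partial D$ be points other than corners, each identified with a nearest cell. Suppose that $M\in\{1,2\}$ of the two copies have odd degree exactly at $a$ and $b$. The component of the sources is an open contour with $Y(H)=\langle\sigma_a\sigma_b\rangle_{\La\sm H}^M$. Griffiths' inequality gives $Y(H)\le Y(\emptyset)$.

By \cite[Section 5]{CS}, for two sequences of domains that converge in the Carath\'eodory sense and share a straight boundary near $a$ and $b$, the ratio of these boundary correlations tends to the square root of the ratio of the Poisson kernels. So (H3) holds with $\alpha=M/2$. For $\kappa=4$, equation (\ref{rho}) reads $\alpha=(\rho+2)^2/16$, which gives $\rho=2\sqrt2-2$ and $\rho=2$.

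\medbreak
\emph{Percolation.} Let $N\ge3$, so that $c>1$. The $N$ loop configurations are the domain walls of $N$ independent Ising models on the faces. Call a nearest-neighbor path of faces \emph{vacant} if it crosses no edge of their union. Equivalently, each of the $N$ spins is constant along it.

Take $D=(0,5)\times(0,1)$. Let $\mathcal E$ be the event that a path of faces on which all the spins are $+$ crosses $[1,4]\times[0,1]$ from bottom to top. With $+$ boundary conditions, such a path prevents any contour from meeting both vertical segments at abscissas $1/2$ and $9/2$. By Theorem \ref{main}(i), given $\theta>0$ we can fix $n$ so that $\mathcal E$ has probability less than $\theta$. For this fixed $n$, the same holds for all $x$ near $x_c$.

The event $\mathcal E$ is increasing, so the bound holds for all boundary conditions. By flipping spins, a vacant crossing has probability at most $2^N\theta$, whatever the spins outside the rectangle are. A vacant path from an $n\times n$ box to the outside of the concentric $3n\times3n$ box crosses one of four such rectangles. For small $\theta$, a Peierls argument on boxes then shows that vacant paths from a given face reach distance $R$ with exponentially small probability. By the Borel--Cantelli lemma, almost surely some finite box is surrounded by no vacant circuit. By planar duality, it meets an infinite component of the union.
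\end{proof}

We end with two remarks on what is not proved here.
\begin{itemize}
\item Theorem \ref{main} concerns outermost contours in the Hausdorff topology. It gives no uniform convergence of curves and does not describe the inside of the discs. The inside is not determined by $c$: the contours of $\omega_{1,0}$ become simple loops, whereas a Brownian loop-soup with $c=1/2$ has clusters that are not curves.

\item Hypothesis (H1) is a strong statement, and we have verified it only for models built from the Ising model. For the dilute loop $O(n)$ models, the method reduces convergence to CLE to (H1) and (H2), but we prove neither of them.
\end{itemize}

\end{document}
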